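\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Finiteness and uniformisation of tropical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that compact tropical manifolds without boundary, of given dimension and given non-zero top Chern number, fall into finitely many deformation types. Each type is parametrised by a rational cone modulo a finite group. The same holds with the top self-intersection of the canonical cycle in place of the top Chern number, and for non-singular tropical subvarieties of $\R^n$, uniformly in $n$. The local matroids are arbitrary. We also prove a Sylvester--Gallai theorem for these spaces. In dimension at least two, either a shortest edge ends at a vertex whose matroid has a two-point line, or the manifold is a quotient of a Euclidean building. For surfaces we count the two-point lines by means of the tropical intersection product.
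\end{abstract}

\maketitle

\begin{section}{Introduction}

Tropical manifolds are the spaces obtained by gluing open pieces of Bergman fans of matroids along integer affine maps. Shaw's intersection product on Bergman fans \cite{Shaw}, see also \cite{FR}, was designed for these spaces. It provides them with Chern numbers \cite{LRS1}, \cite{LRS2}, \cite{Man}. As in complex geometry, one would like to know how far these numbers go towards classifying the manifolds.

In dimension one the answer is well known. There are finitely many graphs of genus $g\geq 2$ all of whose vertices have valency at least three, and each carries a cone of metrics. These cones make up the non-singular part of the moduli space of tropical curves \cite{Mik}, \cite{BMV}, \cite{ACP}. In higher dimensions, parameter spaces are known for some embedded classes, such as tropical linear spaces \cite{Spe} and hypersurfaces with a fixed Newton polytope. Cartwright \cite{Cart} has observed that a moduli theory for his tropical complexes would require varying edge lengths. In algebraic geometry the first step towards a moduli space is boundedness, as in the theorems of Matsusaka \cite{Mat}, Alexeev \cite{Ale} and Hacon, McKernan and Xu \cite{HMX}. These theorems do not apply to tropical manifolds, since even the local models need not be realisable.

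The main result of this paper is boundedness for tropical manifolds of every dimension. Throughout, our manifolds have no boundary points at infinity. Let $e(X)$ be the absolute value of the top Chern number of $X$, so that $e(X)=2g-2$ for a compact curve. Theorem \ref{thm:finite} and Corollary \ref{cor:finite} say the following.

\medskip
\emph{For all $d$ and $N$, the compact tropical manifolds $X$ of dimension $d$ with $0<e(X)\leq N$ fall into finitely many types. The manifolds of each type are parametrised by a relatively open rational polyhedral cone modulo a finite group.}
\medskip

The bound on $e(X)$ may be replaced by a bound on the self-intersection $K_X^d$ of the canonical cycle. The statement also holds for non-singular tropical subvarieties of $\R^n$, regarded as abstract manifolds, with no bound on $n$ or on the degree. It fails when $e(X)=0$, see Example \ref{ex:tori}.

Bounding the number of vertices and the local matroids is not hard. The difficulty, which has no counterpart for curves, is that two fans can be joined along an edge in infinitely many ways. These differ by integer shears, one for each two dimensional cell along the edge, and no local condition bounds the shears. We bound them by descent. The balancing condition forces a very negative shear to be accompanied by a very positive one on the same edge. Convexity of the cells then forces a very negative shear on a strictly shorter edge.

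The descent stops at the shortest edges, and studying these leads to our second result. Call a line of a matroid \emph{ordinary} if it has exactly two points. By the Sylvester--Gallai theorem, every real matroid of rank at least three has such a line. Many other matroids have none, for example affine geometries over fields with at least three elements, Steiner triple systems, and their truncations. Each of them defines a non-singular tropical fan. Theorem \ref{thm:SG} shows that such fans almost never fit together.

\medskip
\emph{Let $X$ be as above, with $d\geq 2$. Either some shortest edge of $X$ ends at a vertex whose matroid has an ordinary line, or $X$ is, up to scale, a quotient of a Euclidean building of type $\tilde A_d$.}
\medskip

In the second case all the local matroids are finite projective geometries. For $d\geq3$ the building is the Bruhat--Tits building of $\mathrm{PGL}_{d+1}$ over a division algebra over a local field. No assumption is made on the shape of the cells or on the Chern numbers. Quotients of buildings are familiar as skeleta of $p$-adically uniformised varieties \cite{Mum}. Relations between buildings, tropical linear spaces and modular lattices appear in \cite{JSY}, \cite{BKKUV} and \cite{Hir}.

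Several of the tools are classical. Lemma \ref{lem:triple} is a tropical form of the triple point formula for semistable degenerations, compare \cite{Cart}. Noether's formula for toric surfaces is used as in \cite{LRS2}. Projective geometries are recognised by a theorem of Greene \cite{Gre}, and buildings by a theorem of Tits \cite{Tits}. We do not treat manifolds with boundary at infinity, and we do not describe the singular spaces which would be needed to glue the closures of our cones.

\medskip
The paper is organised as follows. Section \ref{sec:prelim} recalls Bergman fans and Chern numbers, and divides the manifolds under consideration canonically into convex polyhedra. Section \ref{sec:types} introduces shears and proves the finiteness theorem. Section \ref{sec:buildings} proves the uniformisation theorem. In Section \ref{sec:surfaces} we count the ordinary lines of a compact tropical surface in terms of its Chern numbers and its cells.

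\end{section}

\begin{section}{Preliminaries}\label{sec:prelim}

\begin{subsection}{Bergman fans of matroids}

Let $M$ be a loopless matroid of rank $d+1$ on a set $E$, with rank function $r$. Flats of rank $1$, $2$ and $d$ are called points, lines and hyperplanes. For $S\subseteq E$ let $e_S$ be the class of the indicator vector of $S$ in $\R^E/\R(1,\dots,1)$. The \textbf{Bergman fan} $B(M)$ is the union of the cones spanned by $e_{F_1},\dots,e_{F_k}$, taken over all chains of flats
$$\emptyset=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_k\subsetneq F_{k+1}=E.$$
These cones form the \textbf{fine} subdivision. Our sign convention is opposite to that of \cite{Shaw}. Replacing $M$ by its simplification does not change $B(M)$ up to isomorphism. If $P\subset Q$ are flats whose ranks differ by two, and $G_1,\dots,G_m$ are the flats strictly between them, then
\begin{equation}\label{eq:panel}
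e_{G_1}+\dots+e_{G_m}=e_Q+(m-1)e_P .
\end{equation}

For $w\in\R^E$ let $\kappa_M(w)$ be the largest $w$-weight of a basis, and let $M_w$ be the matroid formed by the bases of this weight. Then $w$ lies in $B(M)$ exactly when $M_w$ is loopless. The closures of the loci on which $M_w$ is constant form the \textbf{coarse} subdivision. We use the following facts from \cite{AK}, \cite{FS} and \cite[Section 2]{FR}.

\begin{enumerate}
\item If $w$ is in the relative interior of the fine cone of a chain, then $M_w=\bigoplus_i M|F_{i+1}/F_i$. Near $w$, the fan $B(M)$ is a translate of $B(M_w)$.
\item The span of the smallest coarse cone containing $w$ consists of the vectors constant on each connected component of $M_w$. It is also the largest linear space under which $B(M_w)$ is invariant by translation. Hence the coarse subdivision depends only on the set $B(M)$, and it is pointed exactly when $M$ is connected.
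\item If $M$ is connected, its coarse rays are spanned by the $e_F$ for which $M|F$ and $M/F$ are connected. The local fan along such a ray, taken modulo $\R e_F$, is $B(M|F)\times B(M/F)$.
\end{enumerate}

\begin{lemma}\label{lem:corner}
If $M$ is connected, the primitive generators of a two dimensional coarse cone of $B(M)$ form a basis of the lattice in its span.
\end{lemma}

\begin{proof}
The span consists of the vectors constant on three blocks, so its lattice is $\Z^3/\Z(1,1,1)$. The generators are classes of $0/1$ vectors, and any two independent such classes form a basis.
\end{proof}

\end{subsection}

\begin{subsection}{Tropical manifolds and their cells}

\begin{definition}
A tropical manifold of dimension $d\geq1$ is a connected Hausdorff space with an atlas of charts to open subsets of $d$-dimensional Bergman fans, whose transition maps are locally restrictions of integer affine maps.
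\end{definition}

Here an integer affine map has an integral linear part and an arbitrary translation part. Each point $x$ of a tropical manifold $X$ has a \textbf{local fan} $\Sigma_x$, with a lattice in its span and a coarse subdivision. We call $x$ a \textbf{vertex} if $\Sigma_x$ is pointed. For each vertex $v$ we choose a simple connected matroid $M_v$ and an identification $\Sigma_v=B(M_v)$. A \textbf{non-singular subvariety} of $\R^n$ is the support of a finite connected polyhedral complex in $\R^n$ which is locally a Bergman fan, up to an integer affine isomorphism.

Let $\widehat X_k$ be the set of pairs $(x,\sigma)$, where $\sigma$ is a $k$-dimensional coarse cone of $\Sigma_x$. For $y$ close to $x$, the coarse cones of $\Sigma_y$ correspond to the coarse cones of $\Sigma_x$ containing $y$. This gives a chart from a neighbourhood of $(x,\sigma)$ to a neighbourhood of the origin in $\sigma$. Thus $\widehat X_k$ is an \textbf{integer affine manifold with convex corners}, meaning that it is locally modelled on $k$-dimensional rational convex polyhedral cones. The projection $\widehat X_k\to X$ is proper with finite fibres. The connected components of $\widehat X_k$ are the $k$-dimensional \textbf{cells} of $X$. Faces and vertices of a manifold with convex corners are defined in the same way, using the faces of its local cones.

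\begin{definition}
A tropical manifold is stable if it has finitely many cells, and each of them is isomorphic to a convex polyhedron having a vertex.
\end{definition}

The stable manifolds of dimension one are the finite metric graphs, possibly with unbounded edges, whose vertices have valency at least three. To see that stability is automatic in the cases of interest we use the local-to-global convexity principle \cite{BK}. It states that a proper map from a connected Hausdorff space to $\R^k$, which embeds an open neighbourhood of each point onto a convex set, is an embedding with convex image. The volume argument in the next proof is in the spirit of Carri\`ere \cite{Carr}.

\begin{lemma}\label{lem:polytope}
A compact connected integer affine manifold $S$ with convex corners which has a vertex is a convex polytope.
\end{lemma}

\begin{proof}
We use induction on $k=\dim S$, the case $k=0$ being clear. Let $D:\tilde S\to\R^k$ be the developing map of the universal cover. Normalise it to send a vertex $v$ to $0$, and let $C$ be the local cone at $v$. Choose a linear form $\phi$ which is positive on $C\setminus\{0\}$ and injective on $\Z^k$. For $t\geq0$ let $P_t$ be the connected component of $\{\phi D\leq t\}$ containing $v$.

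If $P_t$ is compact, the convexity principle shows that $D$ embeds it onto a polytope in $C$. It then has a compact neighbourhood on whose frontier $\phi D>t$, so $P_{t'}$ is also compact for $t'$ slightly larger than $t$. Since $P_0=\{v\}$, the set of $t$ for which $P_t$ is compact is an interval $[0,t^*)$. Suppose that $t^*<\infty$, and put $\Omega=\bigcup_{t<t^*}P_t$. The map $D$ is injective on $\Omega$ and has bounded image.

We first show that $\Omega\cap\partial\tilde S$ is relatively compact. Each vertex in $\Omega$ is joined to $v$ by a path of edges in $\Omega$ along which $\phi D$ decreases. The lattice lengths of these edges are bounded below, as $S$ has finitely many edges. The Euclidean lengths of their images are bounded above. So their primitive directions lie in a finite set, and $\phi D$ drops by a definite amount along each. The paths therefore have boundedly many edges, and $\Omega$ contains finitely many vertices. Every point of $\Omega\cap\partial\tilde S$ lies on a proper face of $\tilde S$ through one of these vertices, as one sees by minimising $\phi$ on a facet of some $D(P_t)$. By induction these faces are polytopes, which proves the claim.

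Next we show that $\Omega$ is relatively compact. Otherwise there are points $x_i\in\Omega$ which leave every compact set and whose projections converge to some $y\in S$. Identify a small neighbourhood $U$ of $y$ with the intersection of the local cone $C_y$ and a ball. We may assume that the lifts $U_i\ni x_i$ of $U$ are pairwise disjoint, and disjoint from $\Omega\cap\partial\tilde S$. The convex sets
$$V_i=\{z\in U_i\mid \phi D(z)\leq\phi D(x_i)\}$$
are disjoint subsets of $\Omega$, so $\vol V_i\to0$. Seen in $U$, the set $V_i$ is cut out by $\phi_i(z-x_i)\leq0$, where $\phi_i$ is a linear form of norm one and $x_i\to0$. Pass to a subsequence along which $\phi_i\to\psi$. Since the volumes tend to zero, $\psi\geq0$ on $C_y$. Fix $w$ in the interior of $C_y$, so that $\psi(w)>0$. For large $i$, the half-line $x_i-\R_{\geq0}w$ reaches the boundary of $C_y$ without leaving $V_i$. Thus $U_i$ meets $\Omega\cap\partial\tilde S$, a contradiction.

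Let $U$ be a convex neighbourhood of a point of $\overline\Omega$. The convex set $U\cap\{\phi D<t^*\}$ meets $\Omega$, hence lies in $\Omega$, and it is dense in $U\cap\{\phi D\leq t^*\}$. So $\overline\Omega$ is open and closed in $\{\phi D\leq t^*\}$. Then $P_{t^*}=\overline\Omega$ is compact, contrary to the definition of $t^*$.

Therefore $t^*=\infty$, and $D$ identifies $\tilde S$ with a closed convex set $P\subseteq C$. The function $x\mapsto\vol(P\cap(2x-P))$ on $P$ is finite, continuous and invariant under $\pi_1(S)$, so it is bounded. It would tend to infinity along any half-line in the interior of $P$. Hence $P$ is a polytope. Finally, $\pi_1(S)$ acts freely and fixes the barycentre of $P$, so it is trivial.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $X$ be a compact tropical manifold or a non-singular subvariety of $\R^n$. If $X$ has a vertex, then it is stable.
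\end{proposition}

\begin{proof}
There are finitely many cells. A cell with a vertex is a convex polyhedron, by Lemma \ref{lem:polytope} in the first case and directly by the convexity principle in the second. Let $Y\subseteq X$ be the union of the images of these cells. It is closed and non-empty. A point $x\in Y$ comes from the relative interior of a face of such a polyhedron. Join it by a segment to a vertex $v$ of that face. The local fan is constant along the segment until $v$ is reached, so every pair $(x,\sigma)$ lies in the same cell as some pair $(v,\sigma')$. Thus every cell passing through $x$ has a vertex. It follows that $Y$ is open, so $Y=X$, and all cells have vertices.
\end{proof}

\end{subsection}

\begin{subsection}{Chern numbers}

For $X$ with finitely many vertices put
$$e(X)=\sum_{v}\beta(M_v),$$
where $\beta$ is Crapo's invariant. By \cite{LRS1}, \cite{LRS2} this does not depend on the choice of the $M_v$, and $(-1)^de(X)$ is the top Chern number of $X$. If $X\subset\R^n$ is the tropicalisation of a family of complex varieties, then $(-1)^de(X)$ is the Euler characteristic of a general member \cite{LRS2}. Connected loopless matroids have $\beta\geq1$, so $e(X)>0$ exactly when $X$ has a vertex.

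The \textbf{canonical cycle} $K_X$ gives weight $m-2$ to a codimension one face with $m$ adjacent facets. Write $K_X^d$ for the degree of its $d$-th power under the product of \cite{Shaw}. This power is supported on the vertices.

\begin{lemma}\label{lem:volume}
We have $K_X^d\geq e(X)$.
\end{lemma}

\begin{proof}
After subtracting a multiple of a coordinate, $\kappa_M$ is a convex function on $\R^E/\R(1,\dots,1)$. Since $\kappa_M$ takes the value $r(F)$ on the indicator vector of $F$, equation (\ref{eq:panel}) shows that its divisor on $B(M)$ is the canonical cycle. The product of \cite{Shaw} is compatible with Cartier divisors, so it suffices to prove $\deg(\kappa_M^d\cdot B(M))\geq\beta(M)$.

We use induction on $|E|$. Convex functions have effective divisors on effective cycles, so we may assume that $M$ is simple and connected, of rank at least two. Take $i\in E$. On $B(M)$ we have $\kappa_M=w_i+\kappa_{M/i}$, because $i$ is not a loop of $M_w$. The projection $B(M)\to B(M\backslash i)$ is a tropical modification with divisor $B(M/i)$ \cite{Shaw}, and (\ref{eq:panel}) gives
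$$B(M/i)=(\kappa_{M/i}-\kappa_{M\backslash i})\cdot B(M\backslash i).$$
By the projection formula \cite{AR},
$$\deg(\kappa_M^d\cdot B(M))=\deg(\kappa_{M\backslash i}^d\cdot B(M\backslash i))+\sum_{j=0}^{d-1}\deg(\kappa_{M/i}^j\,\kappa_{M\backslash i}^{d-1-j}\cdot B(M/i)).$$
All terms are non-negative. The first and the last add up to at least $\beta(M\backslash i)+\beta(M/i)=\beta(M)$.
\end{proof}

\end{subsection}

\end{section}

\begin{section}{Deformation types of tropical manifolds}\label{sec:types}

In this section $X$ is stable. Its one dimensional cells are called \textbf{edges}, and lengths are always lattice lengths. Consider a bounded edge with endpoints $v$ and $v'$, which may coincide, and with outgoing primitive vectors $u$ and $u'$ at its two ends. Parallel transport along the edge is an integer linear isomorphism $\theta$ from the local fan of $\Sigma_v$ at $u$ to the local fan of $\Sigma_{v'}$ at $u'$. We use it to identify their spans, so that $u'=-u$. The quotient of this fan by $\R u$ is the \textbf{transversal fan} of the edge.

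The coarse rays of the transversal fan are the \textbf{wings} of the edge. A wing $\sigma$ determines a two dimensional cell, together with a side of that cell lying along the edge. Let $w_\sigma$ and $w'_\sigma$ be the outgoing primitive vectors of the two neighbouring sides, at $v$ and at $v'$. By Lemma \ref{lem:corner} they agree modulo $\Z u$.

\begin{definition}
The shear of the wing $\sigma$ is the integer $c_\sigma$ such that $w_\sigma-w'_\sigma=c_\sigma u$.
\end{definition}

The shear does not depend on the orientation of the edge. The sides of a triangle have shear $1$, and those of a parallelogram have shear $0$.

\begin{lemma}\label{lem:triple}
Let $a_\sigma$ be integers such that $\sum_\sigma a_\sigma w_\sigma=\nu u$. Then $\sum_\sigma a_\sigma w'_\sigma=\nu'u'$ for some integer $\nu'$, and
$$\sum_\sigma a_\sigma c_\sigma=\nu+\nu'.$$
If all $a_\sigma$ are non-negative, then $|\nu|$ and $|\nu'|$ are at most $\sum_\sigma a_\sigma$.
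\end{lemma}

\begin{proof}
The first claim follows by summing the definition of the shears. For the second, write $u=e_F$ and choose $i\in F$ and $j\notin F$. The linear form $x_i-x_j$ takes the value $1$ on $u$, and takes values in $\{-1,0,1\}$ on the vectors $w_\sigma$. The same argument applies at $v'$.
\end{proof}

\begin{example}\label{ex:shear}
Join two standard tropical planes $B(U_{3,4})$ by an edge. There are three wings, and at either end their vectors add up to minus the direction of the edge. So the shears satisfy $c_1+c_2+c_3=-2$. Every triple of integers with this sum defines an isomorphism $\theta$, and hence a tropical structure on a neighbourhood of the edge. The local matroids alone therefore give no bound on the shears.
\end{example}

A bound will come from the convexity of the cells.

\begin{lemma}\label{lem:polygon}
Let $P$ be a two dimensional cell, with a bounded side of length $L$ and shear $c$.
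\begin{enumerate}
\item If $c\geq2$, then $P$ is bounded and all its other sides are shorter than $L$.
\item If $c=1$, then $P$ is bounded. If moreover no side is shorter than $L$, then $P$ is a triangle with three sides of length $L$.
\item If $P$ is bounded and has $s$ sides, their shears add up to $12-3s$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates given by the basis $u,w_\sigma$, the side joins $(0,0)$ to $(L,0)$, and by convexity
$$P\subseteq\{(x,y)\mid x\geq0,\ y\geq0,\ x+cy\leq L\}.$$
For $c\geq1$ this set is a triangle of height $L/c$. A side of $P$ which is not horizontal has length at most $L/c$. A horizontal side at height $y>0$ has length at most $L-cy$. This proves (1). In the situation of (2), the side along $x=0$ has length at least $L$, so $P$ contains all three corners of the triangle.

The primitive inner normals of the side and its two neighbours are $(0,1)$, $(1,0)$ and $(-1,-c)$. Hence $c$ is the self-intersection of the corresponding divisor on the toric surface of $P$, which is smooth by Lemma \ref{lem:corner}. Part (3) is then the formula of \cite[Section 2.5]{Ful}.
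\end{proof}

\begin{definition}
The type of $X$ consists of its graph of vertices and edges, the fans $\Sigma_v$ with their lattices, the bijection between the coarse rays of $\Sigma_v$ and the ends of edges at $v$, and the isomorphisms $\theta$ along the bounded edges. Types are considered up to isomorphism of these data.
\end{definition}

Thus the type forgets only the lengths of the edges. An automorphism of a type is determined by its action on the ends of edges, so the automorphism group of a type is finite.

Let $\mathcal C(X)$ be the set of positive functions $\ell$ on the bounded edges for which every bounded two dimensional cell closes up. This means that $\sum_i\ell_iu_i=0$, where $u_1,\dots,u_s$ are the primitive directions of the sides of the cell in cyclic order. It is a relatively open rational polyhedral cone.

\begin{proposition}\label{prop:cone}
The isomorphism classes of stable manifolds having the type of $X$ are in bijection with the quotient of $\mathcal C(X)$ by the automorphism group of the type.
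\end{proposition}

\begin{proof}
The vertices of the cells of $X$ are the pairs $(v,\tau)$, where $v$ is a vertex and $\tau$ is a coarse cone of $\Sigma_v$. Two such pairs are the ends of an edge of a cell exactly when the corresponding map $\theta$ sends $\tau+\R u$ to $\tau'+\R u'$. The graph of a polyhedron with a vertex is connected. So the type determines the cells, their face relations, and the normal fan of each cell.

Let $\ell\in\mathcal C(X)$ and let $P$ be a cell. Starting from one vertex of $P$, place the others by following its edges in their old directions with the lengths given by $\ell$. This is consistent, because the complex of bounded faces of $P$ is simply connected and its polygons close up. The new points define a continuous piecewise linear function on the normal fan of $P$. As $\ell$ is positive, this function is strictly convex across each interior wall. The support of the normal fan is convex, so we obtain the support function of a polyhedron $P_\ell$ with the same normal fan as $P$. Up to translation, it is the only such polyhedron with these edge lengths.

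The construction is compatible with passing to faces, so the $P_\ell$ glue to a space $X_\ell$. A neighbourhood of an interior point of $P_\ell$ in $X_\ell$ is assembled from the same tangent cones as a neighbourhood of an interior point of $P$ in $X$. It therefore has a chart to the same local fan. The transition maps are affine, with the same linear parts as in $X$. Thus $X_\ell$ is a stable manifold with the type of $X$ and with edge lengths $\ell$.

Conversely, the edge lengths of any manifold of this type lie in $\mathcal C(X)$. An isomorphism of types which preserves lengths induces a homeomorphism which is affine on each cell. It is a linear isomorphism on the local fans at the vertices, and hence on the local fans along all cells. So it is an isomorphism of tropical manifolds. Every isomorphism arises in this way, since the cells are intrinsic.
\end{proof}

\begin{theorem}\label{thm:finite}
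For all $d$ and $N$, there are only finitely many types of stable tropical manifolds $X$ of dimension $d$ with $e(X)\leq N$.
\end{theorem}

\begin{proof}
There are at most $N$ vertices, and $\beta(M_v)\leq N$ for each. The beta invariant of a minor of a connected matroid is at most that of the matroid \cite{Ox}. Since $\beta(U_{2,m})=m-2$, every line in a minor of $M_v$ has at most $N+2$ points. Counting the lines through a point and using induction on the rank, we find that $M_v$ has at most $(N+2)^d$ points. So the $M_v$ belong to a finite list, and there are finitely many possibilities for the graph of $X$. This settles the case $d=1$, and we now assume $d\geq2$.

The vectors $u$ and $w_\sigma$ span the local fan along an edge. Hence $\theta$ is determined by the bijection which it induces between the wings at the two ends, together with the shears. There are finitely many bijections, so it remains to bound the shears.

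The cone generated by a Bergman fan is a linear space, since the vectors of the points span it and add up to zero. The same is then true of a transversal fan. So for each edge there are \emph{positive} integers $a_\sigma$ with $\sum a_\sigma w_\sigma\in\Z u$, which may be chosen to depend only on $M_v$ and $u$. Choose $A=A(d,N)$ bounding all the sums $\sum a_\sigma$, the number of edges of $X$, and the total number of two dimensional coarse cones of the fans $\Sigma_v$. In particular a polygon of $X$ has at most $A$ sides.

Suppose all shears along some edge are at most $t$, where $t\geq1$. By Lemma \ref{lem:triple} we have $\sum a_\sigma c_\sigma\geq-2A$. So each wing satisfies $a_\sigma c_\sigma\geq-2A-At$, and thus
\begin{equation}\label{eq:lower}
c_\sigma\geq-3At .
\end{equation}

Number the bounded edges in order of non-decreasing length. We claim that all shears along the $j$-th edge are at most $t_j=(6A^2)^{j-1}$. Let $c\geq2$ be a shear along the $j$-th edge. By part (1) of Lemma \ref{lem:polygon}, its cell is a polygon whose other sides lie on strictly shorter edges. In particular $j>1$. By induction and (\ref{eq:lower}), each of these sides has shear at least $-3At_{j-1}$. If the polygon has $s$ sides, part (3) of the lemma gives
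$$c\leq12-3s+3A(s-1)t_{j-1}\leq3+3A^2t_{j-1}\leq t_j .$$
This proves the claim. Applying (\ref{eq:lower}) once more, all shears of $X$ lie between $-3At_A$ and $t_A$.
\end{proof}

\begin{corollary}\label{cor:finite}
Consider all $d$-dimensional compact tropical manifolds, and all $d$-dimensional non-singular subvarieties of the spaces $\R^n$, which satisfy $0<e(X)\leq N$ or $0<K_X^d\leq N$. They are stable and have finitely many types. Their isomorphism classes as abstract manifolds therefore lie in a finite union of relatively open rational cones modulo finite groups. Only finitely many homeomorphism types occur, and the orders of the automorphism groups are bounded in terms of $d$ and $N$.
\end{corollary}

\begin{proof}
Either condition implies that $X$ has a vertex and, by Lemma \ref{lem:volume}, that $e(X)\leq N$. Now apply Proposition \ref{prop:stable}, Theorem \ref{thm:finite} and Proposition \ref{prop:cone}. The type determines the cell complex, and an automorphism of $X$ is determined by its action on the type.
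\end{proof}

\begin{example}\label{ex:tori}
For $k\geq0$ let $X_k$ be the quotient of $\R^2$ by the maps $(x,y)\mapsto(x+1,y)$ and $(x,y)\mapsto(x+ky,y+1)$. These compact tropical surfaces have $e(X_k)=K_{X_k}^2=0$. Their linear holonomy groups are pairwise non-conjugate in $\mathrm{GL}_2(\Z)$, so no two of them are deformations of each other. The positivity assumption in Corollary \ref{cor:finite} is therefore necessary.
\end{example}

\end{section}

\begin{section}{Ordinary lines and Euclidean buildings}\label{sec:buildings}

From now on $d\geq2$. A simple matroid is \textbf{thick} if it has no ordinary line. A vertex $v$ is thick if $M_v$ can be chosen thick, and in this case we always choose it so.

\begin{subsection}{Buildings as tropical manifolds}

Let $\Delta$ be a locally finite thick building of type $\tilde A_d$, see \cite{Ron}. Each vertex $v$ has a label $t(v)\in\Z/(d+1)$. The link of $v$ is the complex of chains of flats of a finite projective geometry $M_v$. A neighbour $y$ of $v$ corresponds to a flat $F_y$ whose rank is $t(y)-t(v)$ modulo $d+1$. Let $\varphi_v$ be the map from the open star of $v$ to $B(M_v)$ which is affine on each simplex, with $v\mapsto0$ and $y\mapsto e_{F_y}$.

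\begin{proposition}\label{prop:building}
The maps $\varphi_v$ form an atlas making $\Delta$ a tropical manifold.
\end{proposition}

\begin{proof}
Let $x$ lie in the relative interior of a simplex $\rho$ containing $v$. Let $f$ be a function on the star of $\rho$ which is affine on each simplex and has integer differences between vertices. It suffices to give a criterion, not involving $v$, for the germ of $f$ at $x$ to be integer affine in the chart $\varphi_v$.

Take a codimension one simplex containing $\rho$, and let $j$ be its missing label. Let $z_\pm$ be its vertices with labels $j\pm1$, and let $y_1,\dots,y_m$ be the vertices which complete it to a facet. We claim that $f$ is integer affine exactly when
\begin{equation}\label{eq:harmonic}
f(y_1)+\dots+f(y_m)=f(z_+)+(m-1)f(z_-)
\end{equation}
for all such simplices. The condition is necessary by (\ref{eq:panel}).

For the converse, assume $f(v)=0$ and let $\emptyset=F_0\subset\dots\subset F_{k+1}=E$ be the chain corresponding to $\rho$. View $f$ as a function on the flats in the intervals $[F_i,F_{i+1}]$, vanishing on $\emptyset$ and $E$. As $i$ varies, the sets $G\setminus F_i$, for $G\subseteq F_{i+1}$ covering $F_i$, partition $E$. Choose $a\in\Z^E$ whose sum over each such set is $f(G)-f(F_i)$. By (\ref{eq:panel}), (\ref{eq:harmonic}) and induction on the rank, $f(G)=\sum_{p\in G}a_p$ for all flats $G$ in these intervals. In particular the coordinates of $a$ add up to zero, so $a$ is the required linear form.
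\end{proof}

Suppose a group $\Gamma$ acts freely and cocompactly on $\Delta$ by simplicial automorphisms, each of which shifts the labels by a constant. Then $\Gamma\backslash\Delta$ is a compact tropical manifold, which we call a \textbf{building quotient}. All its vertices are thick, and all its edges have length one.

\end{subsection}

\begin{subsection}{The uniformisation theorem}

Let $M$ be thick. An interval $[P,Q]$ of length two in its lattice of flats has at least three middle elements. Indeed, if $Q$ is spanned by $P$ and two points, then the points of the line joining them span distinct flats with $P$. It follows that for all flats $P\subsetneq Q$, the minor $M|Q/P$ has a thick simplification, and so is connected. Hence the fine and coarse subdivisions of $B(M)$ agree.

Consider an end of an edge at a thick vertex, with direction $e_F$. The \textbf{factors} at this end are those of the matroids $M|F$ and $M/F$ which have rank at least two. We call the first the \textbf{lower} factor and the second the \textbf{upper} factor. The wings of the edge correspond to the proper non-empty flats of the factors.

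\begin{lemma}\label{lem:factors}
Suppose that both ends of a bounded edge are at thick vertices. Then $\theta$ matches the factors at one end with those at the other, and induces isomorphisms of their lattices of flats. Let $G$ be a proper non-empty flat of a factor, and let $\sigma_1,\dots,\sigma_m$ be the wings given by $G$ and by the points of this factor outside $G$. Then $m\geq3$, and
$$c_{\sigma_1}+\dots+c_{\sigma_m}=\begin{cases}2&\text{if the factor is lower at both ends,}\\ m&\text{if it is lower at one end and upper at the other,}\\ 2m-2&\text{if it is upper at both ends.}\end{cases}$$
\end{lemma}

\begin{proof}
Each codimension one cone of the transversal fan gives a relation (\ref{eq:panel}) in one of the factors, with at least three terms on the left. On the right, $e_Q$ has coefficient one and $e_P$ has coefficient at least two. Here $e_Q$ vanishes if $Q$ is the top of the factor, and $e_P$ vanishes if $P$ is the bottom. So the points of the factors are exactly the rays which never occur on the right with coefficient one. Thus $\theta$ sends points to points.

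The only linear relations among the vectors of the points are that those of each factor add up to zero. So $\theta$ respects the division of the points into factors. The vector of a flat is the sum of the vectors of its points, and hence $\theta$ preserves flats.

A line through a point outside $G$ meets $G$ in at most one point, so $m\geq3$. The flats of $\sigma_1,\dots,\sigma_m$ partition the factor. In $B(M)$ we therefore have $\sum w_{\sigma_i}=e_F$ for a lower factor, and $\sum w_{\sigma_i}=e_E+(m-1)e_F=(m-1)e_F$ for an upper one. The formula now follows from Lemma \ref{lem:triple}.
\end{proof}

\begin{theorem}\label{thm:SG}
Let $X$ be a stable tropical manifold of dimension $d\geq2$ with at least one bounded edge. Suppose that both ends of every shortest edge are at thick vertices. Then $X$ is compact and, after rescaling, it is isomorphic to a building quotient. In particular every $M_v$ is a finite projective geometry.
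\end{theorem}

\begin{proof}
Rescale so that the shortest edges have length one. A \textbf{small triangle} is a triangular cell with sides of length one. Its vertices are thick. By Lemma \ref{lem:polygon}, every wing of a shortest edge has shear at most one, with equality exactly when its cell is a small triangle.

\medskip
\emph{The shortest edges.} Since $2m-2>m$ for $m\geq3$, Lemma \ref{lem:factors} shows that no factor of a shortest edge is upper at both ends. Call a shortest edge \textbf{alternating} if each of its factors is lower at one end and upper at the other. The flats $F$ and $F'$ at its ends then satisfy
\begin{equation}\label{eq:ranks}
r(F)+r(F')=d+1 .
\end{equation}
By the same lemma, every wing of an alternating edge belongs to a set of $m$ wings whose shears add up to $m$. So all its wings are small triangles.

If a shortest edge is not alternating, one factor is lower at both ends. There can then be no upper factor, so $F$ and $F'$ are both hyperplanes. The sums in Lemma \ref{lem:factors} equal $2$, which lies strictly between $0$ and $m$. Hence some wings of this edge are small triangles and some are not. In either case we see that $X$ contains a small triangle.

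\medskip
\emph{All edges are alternating.} Let $v$ be a vertex of a small triangle. We show that all edges at $v$ are alternating.

Suppose first that $d\geq3$. One of the two sides of the triangle at $v$ corresponds to a flat which is not a hyperplane, so this side is alternating. If the edge of a flat $F$ is alternating, then the edges of all flats comparable with $F$ are shortest. They are alternating whenever these flats are not hyperplanes. Any two points lie on a line, and lines are not hyperplanes. It follows that the edges of all flats of rank less than $d$ are alternating. Every two dimensional cone of $\Sigma_v$ has a ray of this kind, so all two dimensional cells at $v$ are small triangles. The edges of the hyperplanes are then shortest and have only small triangles as wings. Hence they are alternating too.

Now suppose that $d=2$. Each corner of a small triangle consists of a point and a line, so three of the six ends of its sides are points. No side has a point at both ends, since its factor would be upper at both. So each side has a point at exactly one end, and is alternating. Therefore a cell which shares an edge with a small triangle is again a small triangle. The incidence graph of points and lines of $M_v$ is connected, so all edges at $v$ are alternating.

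In both cases, the neighbours of $v$ are again vertices of small triangles. As $X$ is connected, all its edges are alternating and all its vertices are thick. There are no unbounded edges, so $X$ is compact. A vertex of a facet has exactly $d$ neighbours in that facet, and these are pairwise adjacent. So in the chart at $v$, the facets through $v$ are the simplices with vertices $0,e_{F_1},\dots,e_{F_d}$, for the maximal chains of flats of $M_v$.

\medskip
\emph{The local matroids.} Let $W_k(M)$ denote the number of flats of rank $k$. By (\ref{eq:ranks}), an edge has a point at one end exactly when it has a hyperplane at the other. Hence
$$\sum_vW_1(M_v)=\sum_vW_d(M_v).$$
Greene's theorem \cite{Gre} states that $W_1\leq W_d$ for a geometric lattice of rank $d+1$, with equality only if the lattice is modular. So every $M_v$ is modular. Being thick, it is a projective geometry.

\medskip
\emph{The universal cover.} Assign to an oriented edge the rank of the flat at its initial end, modulo $d+1$. By (\ref{eq:ranks}) this changes sign with the orientation. Consider a triangle $vyz$, where $y$ and $z$ correspond to flats $F\subset G$ of $M_v$. Along the edge $vy$, this triangle is the wing given by a flat of rank $r(G)-r(F)$ in the upper factor at $v$. By Lemma \ref{lem:factors} it is given by a flat of the same rank in the lower factor at $y$. So the edge $yz$ is assigned $r(G)-r(F)$, and we have defined a cocycle. On the universal cover $\tilde X$ it is the coboundary of a labelling of the vertices by $\Z/(d+1)$. Each facet has one vertex with each label.

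Declare two facets of $\tilde X$ to be $j$-adjacent if they share their codimension one face omitting the label $j$. This defines a connected chamber system. Its residues of rank $d$ are the sets of facets through a vertex, and by the previous step they are buildings of type $A_d$. So the chamber system has type $\tilde A_d$, and its spherical residues of rank three are buildings. By Tits' theorem \cite{Tits}, \cite[Chapter 4]{Ron}, the universal $2$-cover of such a chamber system is a building $\Delta$. Buildings are simply $2$-connected \cite[Chapter 4]{Ron}, so the covering is an isomorphism on each residue of rank $d$. The induced map $\Delta\to\tilde X$ is thus an isomorphism on the open star of every vertex. It is therefore a topological covering, and hence a homeomorphism.

The building is thick and locally finite. The group $\pi_1(X)$ acts on it freely and cocompactly, and shifts the labels by constants. We have seen that the charts at the vertices are the maps $\varphi_v$ of Proposition \ref{prop:building}. So $X$ is a building quotient.
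\end{proof}

\begin{corollary}
Let $X$ have dimension $d\geq2$.
\begin{enumerate}
\item If $X$ is a non-singular subvariety of $\R^n$ with at least two vertices, then some shortest edge ends at a vertex whose matroid has an ordinary line.
\item If $X$ is compact, $e(X)>0$ and all vertices are thick, then $X$ is a building quotient up to scale, and $\mathcal C(X)$ is a ray. For $d\geq3$ the universal cover of $X$ is the Bruhat--Tits building of $\mathrm{PGL}_{d+1}(D)$, where $D$ is a finite dimensional division algebra over a non-archimedean local field.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases $X$ is stable by Proposition \ref{prop:stable}. A subvariety of $\R^n$ of positive dimension is not compact, by the balancing condition, and this gives (1). In (2), Theorem \ref{thm:SG} applies to every manifold with the type of $X$, so all edges of such a manifold have equal length. The last statement is the classification of locally finite thick buildings of type $\tilde A_d$ for $d\geq3$, due to Bruhat and Tits, see \cite{Wei}.
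\end{proof}

\end{subsection}

\end{section}

\begin{section}{Two dimensional tropical manifolds}\label{sec:surfaces}

For surfaces, summing Lemma \ref{lem:triple} over all edges gives a count of the ordinary lines. For a simple connected matroid $M$ of rank three, let $o(M)$ be the number of ordinary lines plus the number of points lying on only two lines. Put $o(X)=\sum_vo(M_v)$. Write $s(P)$ for the number of sides of a polygon $P$.

\begin{proposition}\label{prop:count}
For a compact tropical surface $X$ with $e(X)>0$,
$$2\,o(X)=3e(X)-K_X^2+4\sum_P\bigl(s(P)-3\bigr),$$
where $P$ runs over the two dimensional cells.
\end{proposition}

\begin{proof}
The transversal fan of an edge is a tropical line, so Lemma \ref{lem:triple} applies with all $a_\sigma=1$. Let $\nu_v$ be the sum of the resulting numbers $\nu$ over the ends at $v$, and let $f_v$ be the number of two dimensional coarse cones of $\Sigma_v$. By Lemmas \ref{lem:triple} and \ref{lem:polygon} we have $\sum_v\nu_v=\sum_P(12-3s(P))$. Also $\sum_vf_v=\sum_Ps(P)$. Hence
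$$\sum_v(f_v-\nu_v)=4\sum_P(s(P)-3).$$
Let $M_v$ have $n$ points and $l$ lines. The contribution of $v$ to $3e(X)-K_X^2$ is $l-n$ \cite[Section 3]{Man}. So it remains to show that $f_v-\nu_v=2\,o(M_v)-(l-n)$.

Suppose first that every point lies on at least three lines. Write $o=o(M_v)$, and let $I$ be the number of incident pairs of a point and a line. The coarse rays are given by the points and the non-ordinary lines, and $f_v=I-o$. A non-ordinary line has $\nu=1$. By (\ref{eq:panel}), a point lying on $m$ lines, of which $j$ are ordinary, has $\nu=m-1-j$. Thus $\nu_v=(l-o)+(I-n-2o)$, and the formula follows.

Otherwise $M_v$ is the union of two intersecting lines with $m_1,m_2\geq3$ points, and $\Sigma_v$ is a product of two tropical lines. Then $f_v=m_1m_2$ and $\nu_v=0$. Moreover $o(M_v)=(m_1-1)(m_2-1)+1$ and $l-n=(m_1-2)(m_2-2)$, so the formula holds again.
\end{proof}

By the de Bruijn--Erd\H{o}s inequality $l\geq n$ we have $3e(X)\geq K_X^2$, as observed for fans in \cite{Man}. Proposition \ref{prop:count} therefore makes Theorem \ref{thm:SG} quantitative for surfaces. At most $2\,o(X)$ vertices have a matroid other than a projective plane, and at most $o(X)/2$ cells are not triangles.

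\begin{example}
Suppose every vertex of $X$ is a standard tropical plane, and let $V$ be the number of vertices. Then $e(X)=K_X^2=V$ and $o(X)=6V$, so $\sum_P(s(P)-3)=5V/2$. Since $\sum_Ps(P)=6V$, there are $7V/6$ polygons, and $V$ is divisible by six. The smallest case is attained by the theta divisor of a generic principally polarised tropical abelian threefold, which consists of four hexagons and three parallelograms.
\end{example}

\end{section}

\end{document}
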